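# Bipartite Matching with Adaptive Probabilities: $\tilde O(n^{4/3})$ Demand Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We present AdaMatch, a method for bipartite matching that discovers edges by sampling, with probabilities recomputed in every round from a dual residue. On a graph with $n$ vertices per side, it finds a matching within $\varepsilon n$ of the maximum in $\tilde O(\varepsilon^{-1/2})$ rounds, reading $\tilde O(n)$ edges per round. The best earlier round bound known to us is $\tilde O(\min\{1/\varepsilon,\sqrt n\})$. An exact variant, AdaMatch+, finds a maximum matching with $O(n^{4/3}\log^{10/3}n)$ demand queries in expectation. This answers Nisan's question of whether the $O(n^{3/2})$ bound can be improved. Our bounds count access to the graph, and local computation is unrestricted.

## 1 Introduction

**Matching with demand queries.** Let $G=(L\cup R,E)$ be an unknown bipartite graph with $|L|=|R|=n\ge2$. Write $\nu(G)$ for the size of a maximum matching. A *demand query* names a vertex $i\in L$ and an ordering of $R$. It returns the first neighbor of $i$ in that ordering, or reports that there is none. In market terms, a bidder is shown prices and names the cheapest acceptable item. The goal is to find a maximum matching with few queries.

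Nisan (2021) introduced this model and observed that it captures most classical matching algorithms. Auctions and the method of Hopcroft and Karp (1973) give $O(n^{3/2})$ queries. His main open problem is to improve this bound or to prove a lower bound.

**Modern methods with stronger queries.** Blikstad et al. (2022) used cutting planes to solve matching with $O(n\log^2n)$ bits of two-party communication, and with as many OR queries on arbitrary sets of pairs. Cheng et al. (2026) gave a combinatorial version of that protocol. These methods look for one violated edge at a time, and locating one can take $n$ demand queries. Blikstad et al. accordingly put demand queries first in their list of open problems, with known bounds $\Omega(n)$ and $O(n^{3/2})$.

**Rounds of interaction.** A related question is how often the whole graph must be consulted to get within $\varepsilon n$ of the optimum. Auctions take $\tilde O(1/\varepsilon^2)$ rounds (Dobzinski et al., 2014; Assadi et al., 2021). The best streaming algorithms take $\tilde O(1/\varepsilon)$ passes (Ahn and Guha, 2018; Assadi et al., 2022; Assadi, 2024). Interior-point protocols solve the exact problem in $\tilde O(\sqrt n)$ iterations (Gholizadeh and Jiang, 2025; van den Brand et al., 2026). All of these bounds are at least of order $\sqrt n$ at $\varepsilon=n^{-1/2}$, which is the bottleneck accuracy for demand queries.

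**Selection probabilities.** Clarkson (1995) solves linear programs by sampling constraints and doubling the weights of the violated ones. Assadi (2024) applies this to matching: sample edges, compute a minimum vertex cover of the sample, and double the weights of the uncovered edges. That analysis allows any minimum cover and gives $O(\log n/\varepsilon)$ rounds.

**Adaptivity.** Csiba, Qu and Richtárik (2015) attach a *dual residue* to each dual variable of a learning problem. They sample variables in proportion to their weighted residues and bound the duality gap by the resulting progress. We borrow their term and use a similar sampling rule for edges, which are the dual variables of the vertex cover problem. **We measure the residue against a distribution over covers, in a way that does not depend on scale. The error then depends on how often the distribution separates the endpoints of an optimal edge, and we choose the distribution to keep this small.**

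*Outline:* Section 2 states the results. Section 3 defines the residue and the algorithm, and Section 4 analyzes it. Section 5 gives the exact variant. The lemmas are proved in the appendix.

## 2 Contributions

**Fewer rounds.** AdaMatch reaches additive error below $\varepsilon n$ in $O(\varepsilon^{-1/2}\log^4n)$ rounds, each revealing $O(n\log n)$ edges (Theorem 7). A round can be carried out by demand queries, by one round of a blackboard protocol, or by one streaming pass (Corollary 8).

**Fewer demand queries.** AdaMatch+ always returns a maximum matching and makes $O(n^{4/3}\log^{10/3}n)$ queries in expectation (Theorem 9). To our knowledge, this is the first improvement of the exponent $3/2$.

**Sources of the technique.** Besides Clarkson's reweighting, we use two known devices.

- The exponential kernel of Section 3 is related to the entropy potential of Khandekar et al. (2007) and to the exponential demands of Haeupler et al. (2022).
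- The entropic rule for raising budgets comes from online covering (Buchbinder and Naor, 2009; Buchbinder et al., 2014).

Stopping an approximate method early and finishing with augmenting paths is classical. The same balance gives the exponent $4/3$ for unit-capacity flow in Kathuria et al. (2020), whose interior-point method reads every edge.

**What is not claimed.** We do not determine the optimal exponent, which now lies in $[1,4/3]$. The algorithms are randomized. They optimize over distributions on exponentially many sets, which is free in query and communication models but gives no running-time improvement. For this reason we report no experiments.

## 3 The Algorithm: AdaMatch

Put $V=L\cup R$, $N=2n$ and $\ell=\ln N>1$. We encode a candidate vertex cover by a set $S\subseteq V$:
$$C(S)=(L\setminus S)\cup(R\cap S),\qquad c(S)=|C(S)|.$$
A pair $e=(i,j)\in L\times R$ *leaves* $S$ if $i\in S$ and $j\notin S$. It *enters* $S$ if $i\notin S$ and $j\in S$. A leaving pair has no endpoint in $C(S)$, an entering pair has two, and every other pair has one.

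The algorithm holds a set $H\subseteq E$ of known edges. Call $S$ *$H$-closed* if no edge of $H$ leaves it, that is, if $C(S)$ covers $H$. By König's theorem, the family
$$\mathcal K(H,k)=\{S\subseteq V:\ S\text{ is $H$-closed and }c(S)\le k\}$$
is empty exactly when $\nu(H)>k$.

Let $\pi$ be a distribution over subsets of $V$. Write $p_e^-$ and $p_e^+$ for the probabilities that $e$ leaves and enters $S\sim\pi$. Define
$$d_\pi(u,v)=\Pr_{S\sim\pi}\big[S\text{ contains exactly one of }u,v\big].$$
This is a pseudometric bounded by $1$. It is linear in $\pi$, and $d_\pi(e)=p_e^-+p_e^+$.

For any matching $M$, counting endpoints in $C(S)$ gives
$$c(S)\ge|M|+\#\{e\in M\text{ entering }S\}-\#\{e\in M\text{ leaving }S\}.$$
Hence, if $\pi$ is supported on sets with $c(S)\le k$,
$$\sum_{e\in M}(p_e^--p_e^+)\ \ge\ |M|-k. \tag{1}$$

**Definition 1 (Dual residue).** The residue of a pair $e$ under $\pi$ is $\kappa_e=p_e^-/d_\pi(e)\in[0,1]$. We set $\kappa_e=0$ if $d_\pi(e)=0$.

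**Definition 2 (Consistency).** A distribution is *consistent* with $H$ if it is supported on $H$-closed sets.

Under a consistent distribution, known edges have residue zero. The graph is accessed only through the following routine. Initially $H=\emptyset$ and $w_e=n^{-2}$ for every pair $e$.

> **Algorithm 1: Probe$(\pi)$**
>
> 1. Compute the residue $\kappa_e$ of every pair $e\in L\times R$.
> 2. Put each pair in a set $X$ independently, with probability $\min\{1,w_e\kappa_e\}$.
> 3. Learn $X\cap E$ and add it to $H$.
> 4. Set $w_e\leftarrow(1+\kappa_e)w_e$ for every pair $e$.

We call one probe a *round*. Put
$$\Lambda=2N\ell,\qquad \Gamma=\log_2\!\big(2n^2(\Lambda+1)\big)=O(\log n).$$
The first lemma says that probes are cheap and that no edge can keep a large residue for long.

**Lemma 3.** *Consider at most $m$ probes. Suppose that each uses a distribution that is determined by the earlier outcomes and is consistent with the current $H$. With probability at least $1-(m+1)N^{-N}$, both of the following hold:*

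*(a) Every probe finds at most $6(\Lambda+1)$ edges.*

*(b) For every $e\in E$, the residues of $e$ over all probes sum to at most $\Gamma$.*

*Proof.* See the appendix. ∎

To see how this is used, let $M$ be a maximum matching of $G$. Run $T$ probes with distributions $\pi_t$ supported on $\mathcal K(H,k)$. Since $p^-_e=\kappa_e d_\pi(e)$, inequality (1) and Lemma 3 give
$$T(\nu(G)-k)\ \le\ \sum_{t=1}^T\sum_{e\in M}p^-_{t,e}\ \le\ \Gamma\sum_{e\in M}\max_{t\le T}d_{\pi_t}(e). \tag{2}$$
The trivial bound $d_{\pi_t}\le1$ recovers the known rate $\tilde O(n/T)$. We will choose the $\pi_t$ so that the last sum is $\tilde O(n/T)$, even though $M$ is unknown. This gives the rate $\tilde O(n/T^2)$.

Fix $\varepsilon\in[1/n,1]$ and set
$$\delta=\frac{\sqrt{\varepsilon/2}}{\ell},\qquad T=\Big\lceil\frac{16\Gamma}{\delta}\Big\rceil,\qquad \eta=\frac{2\ell}{T},\qquad \rho=\Big\lceil\log_2\frac1\delta\Big\rceil .$$
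Since $\ell\le\sqrt N$, we have $1/N\le\delta<1$. In particular, $\ln(1/\delta)\le\ell$.

A *kernel* is a row-stochastic matrix $Q\in\mathbb R^{V\times V}$. Its row $Q_v$ is a guess at which vertices lie on the same side of $S$ as $v$. The error of this guess is
$$J_v^Q(\pi)=\sum_{u\in V}Q_{vu}\,d_\pi(v,u)\in[0,1],\qquad J^Q(\pi)=\sum_{v\in V}J_v^Q(\pi).$$
We write $J_v^Q(S)$ and $J^Q(S)$ when $\pi$ is the point mass at $S$. Each distribution also defines its own kernel $P^\pi$ and a potential $\Psi$:
$$Z_v(\pi)=\sum_{u\in V}e^{-d_\pi(v,u)/\delta},\qquad P^\pi_{vu}=\frac{e^{-d_\pi(v,u)/\delta}}{Z_v(\pi)},\qquad \Psi(\pi)=\delta\sum_{v\in V}\ln Z_v(\pi).$$
Let $\mathrm{TV}$ denote total variation distance.

**Lemma 4.** *For every distribution $\pi$, every kernel $Q$ and all $u,v\in V$:*

*(a) $J^{P^\pi}(\pi)\le\delta N\ell$.*

*(b) $\mathrm{TV}(P^\pi_u,P^\pi_v)\le 2d_\pi(u,v)/\delta$.*

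*(c) $d_\pi(u,v)\le J_u^Q(\pi)+J_v^Q(\pi)+\mathrm{TV}(Q_u,Q_v)$.*

*Proof.* See the appendix. ∎

Part (c) suggests keeping $J_v^Q(\pi_t)$ below a budget $b_v$ that rises as little as possible. For $a\ge0$ and $b>0$, define
$$h(a,b)=\begin{cases}a\ln(a/b)-a+b,&a>b,\\ 0,&a\le b.\end{cases}$$
The next distribution is a solution of
$$\min_{\pi\text{ supported on }\mathcal K(H,k)}\ \ \sum_{v\in V}h\big(J_v^Q(\pi),b_v\big)+\eta\,\Psi(\pi). \tag{3}$$
The first term charges for exceeding the budgets. The second favors distributions that pull vertices apart. As a result, vertices that stay close are rarely separated by the remaining covers.

The objective is continuously differentiable on a simplex, so a minimizer exists whenever $\mathcal K(H,k)\ne\emptyset$. Ties are broken by a fixed rule.

> **Algorithm 2: AdaMatch$(\varepsilon)$**
>
> **Init:** $k_-=-1$ and $k_+=n$.
>
> **While** $k_+-k_->1$: put $k=\lfloor(k_-+k_+)/2\rfloor$. Set $k_-=k$ if Test$(k)$ returns *yes*, and $k_+=k$ otherwise.
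>
> **Output:** a maximum matching of $H$.
>
> **Test$(k)$:**
>
> 1. Let every entry of $Q$ be $1/N$.
> 2. For epochs $r=0,\dots,\rho$:
>    - Set $b_v=\delta$ for all $v$.
>    - For $t=1,\dots,T$:
>      - If $\mathcal K(H,k)=\emptyset$, return *yes*.
>      - Let $\pi_t$ solve (3).
>      - Set $b_v\leftarrow\max\{b_v,J_v^Q(\pi_t)\}$ for all $v$.
>      - Run Probe$(\pi_t)$.
>    - Replace $Q$ by $Q^+=\frac1T\sum_{t=1}^TP^{\pi_t}$.
> 3. Return *no*.

The set $H$ and the weights $w$ are never reset. The next lemma controls both the budgets and the quality of the new kernel.

**Lemma 5.** *Consider a completed epoch with kernel $Q$, final budgets $b$ and new kernel $Q^+$. If $S$ belongs to the family $\mathcal K(H,k)$ used at each of its $T$ steps, then*
$$J^{Q^+}(S)\le\tfrac12J^Q(S)+\delta N\ell,\qquad \|b\|_1\le\ell\,J^Q(S)+3\delta N\ell^2 .$$

*Proof.* See the appendix. ∎

Lemma 5 holds for every outcome of the probes. We may therefore apply it to a set $S$ chosen after the run.

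## 4 Convergence results

### 4.1 One epoch

Fix a maximum matching $M$ of $G$. It appears only in the analysis. For a kernel $Q$, define
$$B(Q)=\sum_{(i,j)\in M}\mathrm{TV}(Q_i,Q_j).$$

**Proposition 6.** *Suppose that $k\le\nu(G)$ and that the conclusion of Lemma 3(b) holds. Consider a completed epoch of* Test$(k)$ *with kernel $Q$ and final budgets $b$, and put $W=B(Q)+\|b\|_1$. Then*
$$\nu(G)-k\le\frac{\delta W}{16},\qquad B(Q^+)\le\frac W4 .$$

*Proof.* Budgets only increase, so $J_v^Q(\pi_t)\le b_v$ for all $t$ and $v$. By Lemma 4(c), every $(i,j)\in M$ satisfies
$$\max_t d_{\pi_t}(i,j)\le b_i+b_j+\mathrm{TV}(Q_i,Q_j).$$
The edges of $M$ are disjoint, so these bounds sum to at most $W$. Put $U=\sum_t\sum_{e\in M}p_{t,e}^-$. Inequality (2) gives
$$T(\nu(G)-k)\le U\le\Gamma W.$$
The first claim follows because $T\ge16\Gamma/\delta$.

Since $k\le|M|$, inequality (1) gives $\sum_{e\in M}p^+_{t,e}\le\sum_{e\in M}p^-_{t,e}$ for each $t$. Hence $\sum_t\sum_{e\in M}d_{\pi_t}(e)\le2U$. By convexity of total variation and Lemma 4(b),
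$$B(Q^+)\le\frac1T\sum_{t=1}^T\sum_{e\in M}\frac{2d_{\pi_t}(e)}{\delta}\le\frac{4U}{\delta T}\le\frac{4\Gamma W}{\delta T}\le\frac W4. \qquad∎$$

### 4.2 Approximate matching

**Theorem 7.** *Let $\varepsilon\in[1/n,1]$. AdaMatch makes $O(\varepsilon^{-1/2}\log^4n)$ probes. With probability $1-n^{-\Omega(n)}$, every probe finds $O(n\log n)$ edges and the output matching has more than $\nu(G)-\varepsilon n$ edges.*

*Proof.* The number of probes is at most
$$m=\lceil\log_2(n+1)\rceil\,(\rho+1)\,T=O(\varepsilon^{-1/2}\log^4n).$$
Every distribution used is consistent with the current $H$, so Lemma 3 applies. Assume that its conclusions hold. Part (a) bounds the number of edges found per probe.

We claim that if Test$(k)$ returns *no*, then $\nu(G)<k+\varepsilon n$. We may assume $k\le\nu(G)$. Choose a set $S$ in the family $\mathcal K(H,k)$ used at the last step of the test. Since $H$ only grows, $S$ belongs to the family used at every step of the test.

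Let $Q_r$ be the kernel of epoch $r$, and let $\beta_r$ be the $\ell_1$-norm of its final budgets. We have $J^{Q_0}(S)\le N$. Lemma 5 and induction give
$$J^{Q_r}(S)\le2^{-r}N+2\delta N\ell,\qquad\text{and hence}\qquad \beta_r\le2^{-r}N\ell+5\delta N\ell^2 .$$

Put $W_r=B(Q_r)+\beta_r$. All rows of $Q_0$ are equal, so $W_0=\beta_0$. Proposition 6 gives $W_{r+1}\le W_r/4+\beta_{r+1}$. It follows by induction that
$$W_r\le2\cdot2^{-r}N\ell+7\delta N\ell^2 ,$$
because $\frac14\cdot2\cdot2^{-r}+2^{-r-1}=2\cdot2^{-r-1}$ and $\frac74+5\le7$.

As $2^{-\rho}\le\delta$, we obtain $W_\rho\le9\delta N\ell^2$. Applying Proposition 6 to the last epoch yields
$$\nu(G)-k\le\tfrac9{16}\,\delta^2N\ell^2=\tfrac9{16}\,\varepsilon n<\varepsilon n .$$
This proves the claim.

If Test$(k)$ returns *yes*, then $\nu(H)>k$, and this stays true as $H$ grows. The bisection therefore maintains
$$\nu(H)>k_-,\qquad \nu(G)<k_++\varepsilon n.$$
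It ends with $k_+=k_-+1\le\nu(H)$, so $\nu(H)>\nu(G)-\varepsilon n$. ∎

**Corollary 8.** *With probability $1-n^{-\Omega(n)}$, a matching with more than $\nu(G)-\varepsilon n$ edges can be found with each of the following resources:*

*(a) $O(n\varepsilon^{-1/2}\log^5n)$ demand queries.*

*(b) $O(\varepsilon^{-1/2}\log^4n)$ rounds on a public blackboard, with $O(n\log^2n)$ bits written per round in total, when each left vertex knows only its own neighbors.*

*(c) $O(\varepsilon^{-1/2}\log^4n)$ passes over a stream of the edges, with $O(n\varepsilon^{-1/2}\log^6n)$ bits of memory, when only the memory kept between stream items is charged.*

*Proof.* (a) For $i\in L$, let $X_i=\{j:(i,j)\in X\}$. Query $i$ with the not yet found elements of $X_i$ placed first, and repeat until the answer is not such an element. Over all $i$, this learns $X\cap E$ with $n+|X\cap E|$ queries.

(b) The sampling probabilities are determined by the edges found earlier and the rounds in which they were found. Each left vertex can therefore sample its own edges and write them down.

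(c) For the same reason, it suffices to store the found edges with their round numbers. Each edge is sampled as it arrives. ∎

The pass count in (c) is below the $O(\log n/\varepsilon)$ bound of Assadi (2024) when $\varepsilon=o(\log^{-6}n)$. The algorithm of Assadi et al. (2022) uses less memory, $O(n)$ words, but takes $\tilde O(1/\varepsilon)$ passes.

## 5 Exact variant

### 5.1 Description of Algorithm

AdaMatch+ stops the sampling phase once the remaining augmenting paths can be found at the same cost.

> **Algorithm 3: AdaMatch+**
>
> 1. Run AdaMatch with $\varepsilon=\min\{1,\ n^{-2/3}\ell^{10/3}\}$, and let $M'$ be its output.
> 2. Search for an augmenting path of $M'$ in $G$. If there is one, augment and repeat this step.
> 3. Output $M'$.

Each search starts from all unmatched left vertices. A reached left vertex is queried with the unreached right vertices placed first.

- If the answer is an unreached right vertex that is unmatched, the search has found an augmenting path.
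- If the answer is an unreached right vertex that is matched, that vertex and its mate become reached.
- Otherwise the left vertex has no unreached neighbor, and it is retired.

If all reached left vertices are retired, there is no augmenting path. Every query reaches a right vertex or retires a left vertex, so one search uses at most $2n$ queries.

### 5.2 Query cost

**Theorem 9.** *AdaMatch+ always returns a maximum matching of $G$. It makes $O(n^{4/3}\log^{10/3}n)$ demand queries, both in expectation and with probability $1-n^{-\Omega(n)}$.*

*Proof.* The output has no augmenting path, so it is a maximum matching.

On the event of Theorem 7, Step 1 uses $O(n\varepsilon^{-1/2}\ell^5)$ queries and Step 2 performs at most $\varepsilon n+1$ searches. For all but finitely many $n$ we have $\varepsilon=n^{-2/3}\ell^{10/3}$, and the total is
$$O\big(n\varepsilon^{-1/2}\ell^5+\varepsilon n^2\big)=O\big(n^{4/3}\ell^{10/3}\big).$$
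Outside this event the number of queries is still polynomial in $n$. That case contributes $O(1)$ to the expectation. ∎

**Table 1:** Cost of bipartite matching.

| Task | Resource | Earlier bound | This paper |
|---|---|---|---|
| Maximum matching | demand queries | $O(n^{3/2})$ | $\tilde O(n^{4/3})$ |
| Additive error $\varepsilon n$ | demand queries | $O(\min\{n/\varepsilon,\ n^{3/2}\})$ | $\tilde O(\min\{n/\sqrt\varepsilon,\ n^{4/3}\})$ |
| Additive error $\varepsilon n$ | rounds or passes | $\tilde O(\min\{1/\varepsilon,\ \sqrt n\})$ | $\tilde O(1/\sqrt\varepsilon)$ |

## Appendix

### Proofs

**Proof of Lemma 3.** Number the probes $t=1,2,\dots$. Let $H_t$ and $w_{t,e}$ be the known edges and the weights before probe $t$. Let $\pi_t$ and $\kappa_{t,e}$ be its distribution and residues, and put $q_{t,e}=\min\{1,w_{t,e}\kappa_{t,e}\}$. For $z\in\mathbb R^V$, define the set of inverted edges
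$$I(z)=\{(i,j)\in E:\ z_i>z_j\}.$$
This set depends only on the ranks of the entries of $z$, so there are at most $N^N$ such sets.

*Step 1: an inverted set that has not been hit has small weight.* Fix one such set $I$ and put
$$Y_t=\mathbf 1[H_t\cap I=\emptyset]\cdot\exp\Big(\sum_{s<t}\sum_{e\in I}q_{s,e}\Big).$$
Then $Y_1=1$. Conditionally on the earlier probes,
$$\mathbb E\,Y_{t+1}=Y_t\prod_{e\in I}(1-q_{t,e})\exp(q_{t,e})\le Y_t .$$
By the maximal inequality for nonnegative supermartingales, $\sup_tY_t>\exp(\Lambda)$ has probability at most $\exp(-\Lambda)=N^{-2N}$. Take a union bound over $I$. With probability at least $1-N^{-N}$, we have $\sum_{s<t}\sum_{e\in I}q_{s,e}\le\Lambda$ for all $t$ and all inverted sets $I$ disjoint from $H_t$.

An edge outside $H_t$ had $q_{s,e}<1$ for every $s<t$, since otherwise it would have been found. For such an edge,
$$q_{s,e}=w_{s,e}\kappa_{s,e}=w_{s+1,e}-w_{s,e}.$$
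The initial weights sum to $1$. Hence, with probability at least $1-N^{-N}$, for all $t$,
$$\sum_{e\in I(z)}w_{t,e}\le\Lambda+1\quad\text{whenever }I(z)\cap H_t=\emptyset. \tag{4}$$

*Step 2: the residue is an inversion probability.* Draw $S_1,S_2,\dots$ independently from $\pi_t$, and put
$$z_v=\sum_{a\ge1}3^{-a}\,\mathbf 1[v\in S_a].$$
This vector is used only in the analysis. An edge $e$ lies in $I(z)$ exactly when some $S_a$ separates its endpoints and $e$ leaves the first such set. Thus $\Pr[e\in I(z)]=\kappa_{t,e}$.

Every $S_a$ is $H_t$-closed, so $I(z)\cap H_t=\emptyset$. Averaging (4) over $z$ gives
$$\sum_{e\in E}w_{t,e}\kappa_{t,e}\le\Lambda+1 .$$

*Step 3: part (a).* Condition on any history for which (4) holds at time $t$. The number of edges found by probe $t$ is then a sum of independent indicators with mean at most $\Lambda+1$. By the Chernoff bound, it exceeds $6(\Lambda+1)$ with probability at most $2^{-6(\Lambda+1)}\le N^{-N}$. A union bound over the probes and the event of Step 1 gives the stated probability.

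*Step 4: part (b).* Assume (4) for all $t$. Let $e\in E$, and let $t$ be the last probe with $\kappa_{t,e}>0$; if there is none, the claim is trivial. Then $e$ leaves some $H_t$-closed set $S$. Applying (4) to the indicator vector of $S$ gives $w_{t,e}\le\Lambda+1$. Since $1+x\ge2^x$ on $[0,1]$,
$$n^{-2}\,2^{\sum_{s\le t}\kappa_{s,e}}\le w_{t+1,e}\le2(\Lambda+1).$$
Therefore $\sum_s\kappa_{s,e}\le\Gamma$. ∎

**Proof of Lemma 4.** Write $d=d_\pi$, $P=P^\pi$ and $Z_v=Z_v(\pi)$.

(a) The term $u=v$ shows that $Z_v\ge1$. So
$$d(v,u)=\delta\big(\ln(1/P_{vu})-\ln Z_v\big)\le\delta\ln(1/P_{vu}).$$
Hence $J_v^P(\pi)$ is at most $\delta$ times the entropy of $P_v$, and this entropy is at most $\ell$. Summing over $v$ gives the claim.

(b) Put $x=d(u,v)/\delta$. By the triangle inequality, $e^{-d(u,y)/\delta}$ and $e^{-d(v,y)/\delta}$ differ by a factor of at most $e^x$ for every $y\in V$. The same then holds for $Z_u$ and $Z_v$. Thus $P_{uy}\ge e^{-2x}P_{vy}$, and
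$$\mathrm{TV}(P_u,P_v)=\sum_y(P_{vy}-P_{uy})_+\le1-e^{-2x}\le2x .$$

(c) Put $\mu_y=\min\{Q_{uy},Q_{vy}\}$ and $\tau=\mathrm{TV}(Q_u,Q_v)$, so that $\sum_y\mu_y=1-\tau$. Then
$$(1-\tau)\,d(u,v)\le\sum_y\mu_y\big(d(u,y)+d(v,y)\big)\le J_u^Q(\pi)+J_v^Q(\pi).$$
Adding $\tau\,d(u,v)\le\tau$ finishes the proof. ∎

**Proof of Lemma 5.** Let $b^t$ be the budgets after step $t$, so that $b^0_v=\delta$ and $b=b^T$. All budgets lie in $[\delta,1]$. Put
$$P_t=P^{\pi_t},\qquad \lambda_{t,v}=\ln\big(b_v^t/b_v^{t-1}\big)\ge0 .$$

At step $t$, the segment from $\pi_t$ to the point mass at $S$ is feasible for (3). We differentiate the objective along this segment at $\pi_t$. The quantities $d_\pi$ and $J_v^Q(\pi)$ are linear in $\pi$, so the derivative of $\Psi$ is
$$J^{P_t}(\pi_t)-J^{P_t}(S).$$
The derivative of $h(a,b_v^{t-1})$ in $a$ is $\ln\big(\max\{a,b_v^{t-1}\}/b_v^{t-1}\big)$. At $a=J_v^Q(\pi_t)$ it equals $\lambda_{t,v}$. Since $\pi_t$ is a minimizer,
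$$0\le\sum_v\lambda_{t,v}\big(J_v^Q(S)-J_v^Q(\pi_t)\big)+\eta\big(J^{P_t}(\pi_t)-J^{P_t}(S)\big). \tag{5}$$

If $\lambda_{t,v}>0$, then $J_v^Q(\pi_t)=b_v^t$, and the inequality $\ln x\ge1-1/x$ gives
$$\lambda_{t,v}J_v^Q(\pi_t)\ge b_v^t-b_v^{t-1}.$$
If $\lambda_{t,v}=0$, both sides of this inequality vanish. Inserting it into (5), together with Lemma 4(a), yields
$$\eta\,J^{P_t}(S)+\|b^t\|_1-\|b^{t-1}\|_1\le\sum_v\lambda_{t,v}J_v^Q(S)+\eta\,\delta N\ell .$$

Now sum over $t=1,\dots,T$. We have $\eta T=2\ell$ and
$$\sum_t\lambda_{t,v}=\ln(b_v/\delta)\le\ell.$$
Moreover, $\frac1T\sum_tJ^{P_t}(S)=J^{Q^+}(S)$, because $J$ is linear in the kernel. Therefore
$$2\ell\,J^{Q^+}(S)+\|b\|_1-\delta N\le\ell\,J^Q(S)+2\delta N\ell^2 .$$
The first claim follows from $\|b\|_1\ge\delta N$. The second follows from $J^{Q^+}(S)\ge0$ and $\ell\ge1$. ∎
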